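\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{times}
\usepackage{a4wide}

\newcommand{\RR}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{theoremA}{Theorem}
\renewcommand{\thetheoremA}{\Alph{theoremA}}

\begin{document}

\title{A $3^n$ bound in Hadwiger's covering problem\\ via Gaussian transport}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that for $n\geq2000$ every convex body in $\RR^n$ can be covered by $3^n$ smaller homothetic copies of itself. The classical bound of Rogers and Shephard is $4^{n+o(n)}$, and the solution of the slicing problem had lowered it to $(4-c)^n$ for a small constant $c>0$. Our bound comes from a new estimate for the K\"ovner--Besicovitch measure of symmetry: a convex body $K$ with barycenter at the origin satisfies $\Vol(K\cap -K)\geq (0.67)^n\,\Vol(K)$. The previous rate was $1/2+c$, and the simplex has rate $2/e\approx0.736$. The proof uses a contraction of the Gaussian measure defined by a self-consistent Monge--Amp\`ere equation.
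\end{abstract}

\section{Introduction and result.}

Hadwiger's covering problem asks for the least number $N_n$ such that every convex body $K\subset\RR^n$ can be covered by $N_n$ translates of $\lambda K$, for some $\lambda\in(0,1)$ depending on $K$. Equivalently, $N_n$ directions are enough to illuminate the boundary of any convex body. The cube shows that $N_n\geq2^n$, and Hadwiger \cite{hadwiger} conjectured that equality holds. The general upper bounds all start from the following result \cite{rogers,rogerszong}.

\begin{theoremA}[Rogers, Rogers--Zong]\label{thm:rogers}
Let $n\geq3$ and $\vartheta_n=n\log n+n\log\log n+5n$. If $K,L\subset\RR^n$ are convex bodies, then $K$ can be covered by at most $\vartheta_n\Vol(K-L)/\Vol(L)$ translates of $L$.
\end{theoremA}

For centrally symmetric bodies this gives $\vartheta_n2^n$, which has the conjectured exponential order. For general bodies, the Rogers--Shephard inequality \cite{rogersshephard} only gives $\vartheta_n\binom{2n}{n}=4^{n+o(n)}$. The exponential gap is thus due to the lack of symmetry. For a convex body $K$ which is centered, meaning that its barycenter is the origin, we measure symmetry by
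$$\rho(K)=\frac{\Vol(K\cap-K)}{\Vol(K)}.$$
The maximum of this ratio over the translates of $K$ is the K\"ovner--Besicovitch measure of symmetry. It is an old conjecture that the simplex, for which it equals $(2/e+o(1))^n$, is the least symmetric body; see \cite{faryredei,grunbaum,hstv}. Bounding $\rho(K)$ from below is a small ball problem in reverse: if $X,X'$ are independent and uniform on $K$, then
$$\rho(K)=\Vol(K)\,\lim_{r\to0}\frac{\PP(|X+X'|\leq r)}{\Vol(rB_2^n)}.$$
The classical estimate appears in \cite{milmanpajor}.

\begin{theoremA}[Milman--Pajor]
Every centered convex body $K\subset\RR^n$ satisfies $\rho(K)\geq2^{-n}$.
\end{theoremA}

Huang, Slomka, Tkocz and Vritsiou \cite{hstv} gained a factor $e^{c\sqrt n}$ here by means of thin-shell estimates, and showed that the gain carries over to $N_n$. Campos, van Hintum, Morris and Tiba \cite{chmt} replaced this factor by $\exp(cn/L_K^2)$, where $L_K$ is the isotropic constant. The slicing theorem of Klartag and Lehec \cite{kl}, of which Bizeul \cite{bizeul} gave a second proof through small ball estimates, states that $L_K$ is bounded. One of its main geometric consequences is therefore the following.

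\begin{theoremA}[Campos--van Hintum--Morris--Tiba, Klartag--Lehec]\label{thm:chmt}
There is a universal constant $c>0$ such that, for large $n$, every convex body in $\RR^n$ has K\"ovner--Besicovitch measure at least $(1/2+c)^n$, and $N_n\leq(4-c)^n$.
\end{theoremA}

These are the best bounds that we know of. The constant $c$ given by the argument is very small, even with the sharp bound on $L_K$ announced in \cite{openai}. In this paper we obtain a rate which is within nine percent of that of the simplex. The result holds for all log-concave densities.

\begin{theorem}\label{thm:main}
Let $f$ be a centered log-concave probability density on $\RR^n$. Then
$$\rho(f):=\int_{\RR^n}\sqrt{f(x)f(-x)}\,dx\ \geq\ e^{-2n/5}.$$
In particular, every centered convex body $K\subset\RR^n$ satisfies
$$\Vol(K\cap-K)\ \geq\ e^{-2n/5}\,\Vol(K)\ >\ (2/3)^n\,\Vol(K).$$
\end{theorem}

\begin{theorem}\label{thm:cover}
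Let $n\geq3$ and $0<\lambda<1$. Every convex body $K\subset\RR^n$ can be covered by at most $\vartheta_n\,e^{2n/5}(1+1/\lambda)^n$ translates of $\lambda K$. Consequently
$$N_n\ \leq\ \vartheta_n\,(2.984)^n,$$
and $N_n\leq3^n$ for all $n\geq2000$.
\end{theorem}

We settle neither of the two conjectures. A product of centered one-sided exponential densities has $\rho(f)=(2/e)^n$, so the best rate in Theorem \ref{thm:main} lies between $0.670$ and $0.736$. The conjectured value would give the base $e$ in Theorem \ref{thm:cover}.

Our starting point is the entropy argument of \cite{milmanpajor,hstv}, which bounds $\rho$ from below in terms of the conditional entropy $h(X\mid X+X')$. With independent copies of $X\sim f$, this bound is only $(0.561\ldots)^n$ for a product of exponentials. We use instead $X=T(\xi)$ and $X'=T(\xi')$, where $\xi,\xi'$ are negatively correlated standard Gaussian vectors. The map $T=\nabla\varphi$ is the Brenier map from the Gaussian measure to a density proportional to
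\begin{equation}\label{eq:self}
f(x)^{1/3}\,e^{-\varphi^*(x)-\theta\cdot x},
\end{equation}
where $\varphi^*$ is the Legendre transform of the unknown potential $\varphi$ itself. The weight $e^{-\varphi^*}$ cuts off the long tails of $f$, which are responsible for most of its asymmetry, and it forces $B=\nabla^2\varphi$ to satisfy $0<B<I$. The cost of this truncation is controlled by the positive matrix $B^{-1}-I$. As a result, $-\log\rho(f)$ is bounded by a sum over the eigenvalues of $B$, which we estimate with the Monge--Amp\`ere equation.

For this last step we follow the method introduced for the slicing problem in \cite{openai} and simplified by Kipp and Milman \cite{kippmilman}, with earlier computations by Kolesnikov \cite{kolesnikov}. From these works come the ideas of testing the twice differentiated equation against functions of the Hessian, of exploiting the symmetry of third derivatives, and of choosing a position in which a given function of the Hessian has mean zero. The self-consistent density \eqref{eq:self} is reminiscent of moment measures \cite{ck}. We do not use the slicing theorem or any thin-shell estimate.

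\section{Preliminaries}

We write $|\cdot|$ for the Euclidean norm of vectors and the Hilbert--Schmidt norm of matrices and tensors. Real functions act on symmetric matrices through the spectral theorem, and $t_\pm=\max(\pm t,0)$. The differential entropy is denoted by $h$. Throughout, $\xi$ has the standard Gaussian law $\gamma$ on $\RR^n$, and a function written without argument inside an expectation is evaluated at $\xi$.

The Gaussian divergence of a smooth field $U$ of symmetric matrices is the vector field
$$(\delta U)_i(z)=\sum_k\big(z_kU_{ik}(z)-\partial_kU_{ik}(z)\big).$$
If $U$ is bounded and $\delta U$ has at most linear growth, then integration by parts with a cutoff gives, for every smooth Lipschitz map $\Xi:\RR^n\to\RR^n$,
\begin{equation}\label{eq:ibp}
\EE[\delta U\cdot\Xi]=\EE\,\Tr(U\,D\Xi).
\end{equation}
Every $M\in L^2(\gamma)$, with values in a Euclidean space, is an orthogonal sum $\sum_{k\geq0}M_k$ of Hermite components. The component $M_k$ has the parity of $k$, and
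\begin{equation}\label{eq:hermite}
\EE|\nabla M|^2=\sum_kk\,\EE|M_k|^2,\qquad \EE[M(\xi)\cdot M(\xi')]=\sum_kr^k\,\EE|M_k|^2,
\end{equation}
where $\xi'=r\xi+\sqrt{1-r^2}\,\tilde\xi$ with $|r|\leq1$ and $\tilde\xi$ an independent copy of $\xi$. We need a version of the Gaussian Poincar\'e inequality adapted to skewed functions.

\begin{lemma}\label{lem:poincare}
Let $M$ be a bounded $C^1$ field of symmetric matrices. Then
$$\frac54\,\EE|M_-|^2+\frac12\,\EE|M_+|^2\ \leq\ \EE|\nabla M|^2+2|\EE M|^2.$$
\end{lemma}

\begin{proof}
Put $\check M(z)=M(-z)$, so that the even part of $M$ is $(M+\check M)/2$. By \eqref{eq:hermite},
$$\EE|\nabla M|^2+2|\EE M|^2\ \geq\ \EE|M|^2+\EE\Big|\frac{M+\check M}2\Big|^2=\frac32\,\EE|M|^2+\frac12\,\EE\,\Tr(M\check M).$$
A product of two positive semidefinite matrices has nonnegative trace. Together with the symmetry of $\gamma$, this gives
$$\EE\,\Tr(M\check M)\geq-2\,\EE\,\Tr(M_+\check M_-)\geq-2\,\EE|M_+|^2-\frac12\,\EE|M_-|^2.$$
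It remains to use $|M|^2=|M_+|^2+|M_-|^2$.
\end{proof}

Two classical results will be used. The first is the Brascamp--Lieb inequality \cite{bl}: if $X$ has a smooth density $e^{-P}$ with $\nabla^2P>0$, then every smooth Lipschitz function $v$ satisfies
\begin{equation}\label{eq:bl}
\Var\,v(X)\leq\EE\big[\nabla v(X)\cdot(\nabla^2P(X))^{-1}\nabla v(X)\big].
\end{equation}
The second combines Brenier's theorem \cite{brenier}, Caffarelli's regularity theory \cite{cafreg,cf}, and Caffarelli's contraction theorem \cite{cafcontr,kolsurvey} applied to the transport map and to its inverse. For a function $P$ which is not $C^2$, the notation $\alpha I\leq\nabla^2P\leq\beta I$ means that $P-\alpha|x|^2/2$ and $\beta|x|^2/2-P$ are convex.

\begin{theoremA}[Brenier, Caffarelli]\label{thm:caf}
Let $\mu$ be a probability measure with density $e^{-P}$, where $\alpha I\leq\nabla^2P\leq\beta I$ and $\alpha>0$. There is a convex function $\varphi$, unique up to an additive constant, such that $\nabla\varphi$ pushes $\gamma$ forward to $\mu$. It is of class $C^2$ and
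$$\beta^{-1/2}I\leq\nabla^2\varphi\leq\alpha^{-1/2}I.$$
If $P$ is locally $C^{k,1/2}$ for some $k\geq0$, then $\varphi$ is locally $C^{k+2,1/2}$.
\end{theoremA}

In this situation a change of variables gives
\begin{equation}\label{eq:change}
\log\det\nabla^2\varphi(z)=P(\nabla\varphi(z))-\frac{|z|^2}2-\frac n2\log(2\pi),\qquad h(\mu)=h(\gamma)+\EE\log\det\nabla^2\varphi.
\end{equation}

\subsection{Reduction to regular densities}\label{sec:reduction}

Call a function $V$ on $\RR^n$ \emph{regular} if it is smooth and $aI\leq\nabla^2V\leq bI$ for some $0<a\leq b$. It is enough to prove Theorem \ref{thm:main} when $-\log f$ is regular.

To see this, let $f$ be any centered log-concave density and let $\gamma_\eps$ be the centered Gaussian density with covariance $\eps I$. Let $f_\eps$ be the probability density proportional to $e^{-\eps|x|^2/2}(f*\gamma_\eps)$. Then $-\log f_\eps$ is regular, with $a=\eps$ and $b=\eps+1/\eps$. As $\eps\to0$, $f_\eps$ tends to $f$ in $L^1$ with bounded second moments, so its barycenter tends to $0$. The centered translates of $f_\eps$ thus also tend to $f$ in $L^1$. Their square roots converge in $L^2$, so $\rho$ passes to the limit.

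We also note that $\rho(f)$ is unchanged when $f$ is replaced by $|\det A|\,f\circ A$, with $A$ an invertible matrix.

\subsection{A self-consistent transport map}

The next proposition constructs the map behind \eqref{eq:self} and chooses a linear position at the same time.

\begin{proposition}\label{prop:map}
Let $V$ be regular. Let $g:(0,1)\to\RR$ be continuous, with $g(0+)=-\infty$, $g(1-)=+\infty$ and $|g(t)|\leq C(1+|\log\frac t{1-t}|)$ for some $C$. Then there are an invertible matrix $A$, a vector $\theta$, a number $\eps>0$ and a smooth convex function $\varphi$ such that
$$T=\nabla\varphi,\qquad B=\nabla^2\varphi,\qquad U=B^{-1}-I$$
have the following properties:
\begin{enumerate}
\item[(i)] $\eps I\leq B\leq(1-\eps)I$ everywhere;
\item[(ii)] $\delta U=\nabla(V\circ A)(T)+\theta$;
\item[(iii)] $\EE T=0$ and $\EE g(B)=0$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: a map of a compact convex set into itself.}
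Suppose $aI\leq\nabla^2V\leq bI$ and fix a large $R$. Let $\mathcal H$ be the set of symmetric matrices with spectrum in $[-R,R]$. For $H\in\mathcal H$ put $V_H=V\circ e^H$, so that
\begin{equation}\label{eq:VH}
ae^{2H}\leq\nabla^2V_H\leq be^{2H}.
\end{equation}
Set $m_0=\sqrt{1+ae^{-2R}}$ and $m_1=1+be^{2R}$. Let $\mathcal U$ be the set of functions $u$ with
$$m_0I\leq\nabla^2u\leq m_1I,\qquad u(0)=0,\qquad\nabla u(0)=0.$$
This set is convex, and it is compact for locally uniform convergence.

Given $(u,H)\in\mathcal U\times\mathcal H$, there is a unique $p\in\RR^n$ for which the probability measure $\mu$ proportional to $e^{-V_H(x)-u(x)-p\cdot x}dx$ is centered. It is the minimizer of the strictly convex and coercive function $p\mapsto\int e^{-V_H-u-p\cdot x}dx$. Since
$$m_0+ae^{-2R}\geq m_0^2\qquad\text{and}\qquad m_1+be^{2R}\leq m_1^2,$$
Theorem \ref{thm:caf} gives a potential $\varphi$ for $\mu$ whose Hessian $B$ satisfies
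\begin{equation}\label{eq:bounds}
m_1^{-1}I\leq B\leq m_0^{-1}I.
\end{equation}
Hence $\hat u(x)=\varphi^*(x)-\varphi^*(0)-\nabla\varphi^*(0)\cdot x$ belongs to $\mathcal U$. Put $G=\EE g(B)$, and let $\hat H\in\mathcal H$ be obtained from $H+G$ by replacing each eigenvalue with the nearest point of $[-R,R]$.

\emph{Step 2: the map $(u,H)\mapsto(\hat u,\hat H)$ is continuous.}
Let $(u_k,H_k)\to(u,H)$. The functions $V_{H_k}+u_k$ converge locally uniformly, and they lie between $|x|^2/2-C'$ and $C'(1+|x|^2)$ for some $C'$. By dominated convergence, $p_k\to p$, $\mu_k\to\mu$ and $h(\mu_k)\to h(\mu)$.

The maps $\nabla\varphi_k$ are $1$-Lipschitz with mean zero, so they form a relatively compact sequence for locally uniform convergence. Any limit point is the gradient of a convex function and pushes $\gamma$ forward to $\mu$. Therefore $\nabla\varphi_k\to\nabla\varphi$ locally uniformly. The inverse maps $\nabla\varphi_k^*$ are uniformly Lipschitz, so they converge as well, and $\hat u_k\to\hat u$.

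The Hessians $B_k$ are uniformly bounded and converge to $B$ as distributions, hence weakly in $L^2(\gamma)$. As $0<B_k,B\leq I$, the strong concavity of $\log\det$ gives
$$\frac12\,\EE|B_k-B|^2\leq\EE\log\det B-\EE\log\det B_k+\EE\,\Tr\big(B^{-1}(B_k-B)\big).$$
By \eqref{eq:change} the right-hand side tends to $0$. Thus $G_k\to G$ and $\hat H_k\to\hat H$.

\emph{Step 3: the equation at a fixed point.}
By the Schauder--Tychonoff theorem there is a pair with $\hat u=u$ and $\hat H=H$. We take $A=e^H$. The measure $\mu$ is now proportional to $e^{-V_H-\varphi^*-\theta\cdot x}dx$ for some $\theta$. Since $\varphi^*$ is as regular as $\varphi$, repeated use of Theorem \ref{thm:caf} shows that $\varphi$ is smooth. Property (i) follows from \eqref{eq:bounds}, and $\EE T=0$ because $\mu$ is centered. Differentiating \eqref{eq:change} and using $\nabla\varphi^*(T(z))=z$, we get
$$z+\nabla\log\det B=B\big(\nabla V_H(T)+z+\theta\big).$$
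By the symmetry of the third derivatives of $\varphi$, we have $\sum_k\partial_k(B^{-1})_{ik}=-(B^{-1}\nabla\log\det B)_i$. Therefore
$$\delta(B^{-1})=B^{-1}(z+\nabla\log\det B)=\nabla V_H(T)+z+\theta.$$
Since $\delta I=z$, this is (ii).

\emph{Step 4: $G=0$ when $R$ is large.}
Suppose that $G\neq0$. Since $\hat H=H$, the matrix $H+G$ has an eigenvalue outside $[-R,R]$. A corresponding unit eigenvector $v$ satisfies
\begin{equation}\label{eq:cases}
Hv=Rv\ \text{ and }\ v\cdot Gv>0,\qquad\text{or}\qquad Hv=-Rv\ \text{ and }\ v\cdot Gv<0.
\end{equation}
Define a probability measure $\nu$ on $[m_1^{-1},m_0^{-1}]$ by $\int\chi\,d\nu=\EE[v\cdot\chi(B)v]$. Then $v\cdot Gv=\int g\,d\nu$. In the rest of the proof, implied constants depend only on $a$, $b$ and $g$. We have $|g|=O(R)$ on the support of $\nu$. Fix $\tau>0$ such that $g\leq-1$ on $(0,\tau]$ and $g\geq1$ on $[1-\tau,1)$. Note that the Hessian of the potential of $\mu$ is at least $\nabla^2V_H$.

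If $Hv=Rv$, then \eqref{eq:bl} and \eqref{eq:VH} give
$$\int t\,d\nu(t)=\EE[(\xi\cdot v)(T\cdot v)]\leq\Var(T\cdot v)^{1/2}\leq a^{-1/2}e^{-R}.$$
So $\nu((\tau,1))=O(e^{-R})$, and $v\cdot Gv\leq-1+O(Re^{-R})$.

If $Hv=-Rv$, then \eqref{eq:ibp}, (ii), \eqref{eq:bl} and \eqref{eq:VH} give
\begin{align*}
\int\Big(\frac1t-1\Big)d\nu(t)&=\EE[(\xi\cdot v)\,\partial_vV_H(T)]\leq\Var\big(\partial_vV_H(T)\big)^{1/2}\\
&\leq\big(\EE[v\cdot\nabla^2V_H(T)v]\big)^{1/2}\leq b^{1/2}e^{-R}.
\end{align*}
So $\nu((0,1-\tau))=O(e^{-R})$, and $v\cdot Gv\geq1-O(Re^{-R})$. For large $R$ both alternatives in \eqref{eq:cases} are impossible.
\end{proof}

\subsection{Bounding the fluctuations of the Hessian}

The convexity of $V$ prevents the spectrum of $B$ from spreading out too much. Given a nondecreasing function $\ell:(0,1)\to(0,\infty)$ and a number $y_0$, we define
\begin{equation}\label{eq:yw}
y(t)=y_0+\int_{1/2}^t\frac{\ell(s)}s\,ds,\qquad F(t)=\int_0^t\ell(s)^2\,ds,\qquad w(t)=\frac{1-t}t\,F(t).
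\end{equation}

\begin{lemma}\label{lem:energy}
Let $B$ be as in Proposition \ref{prop:map}. Then
$$\frac54\,\EE|y(B)_-|^2+\frac12\,\EE|y(B)_+|^2\ \leq\ \EE\,\Tr\,w(B)+2\,|\EE y(B)|^2.$$
\end{lemma}

\begin{proof}
We may assume that $\ell$ is continuous. Otherwise we replace it by $k\int_{1-1/k}^1\ell(st)\,ds$ and let $k\to\infty$; the corresponding functions $y$ and $w$ converge uniformly on $[\eps,1-\eps]$. By Lemma \ref{lem:poincare}, it then suffices to show that
\begin{equation}\label{eq:energy}
\EE|\nabla(y(B))|^2\leq\EE\,\Tr\,w(B).
\end{equation}
Consider the function
$$\mathcal E=-\sum_{i,j,k}\partial_jU_{ik}\ \partial_k\big(F(B)_{ij}\big).$$
At a given point, choose orthonormal coordinates in which $B$ is diagonal, with entries $\lambda_i$. The tensor $C_{ijk}=\partial_i\partial_j\partial_k\varphi$ is symmetric. Write $F[s,t]=(F(t)-F(s))/(t-s)$ and $F[t,t]=F'(t)$. The formula for the derivative of a matrix function \cite[Theorem V.3.3]{bhatia} gives
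$$\mathcal E=\sum_{i,j,k}C_{ijk}^2\,\frac{F[\lambda_i,\lambda_j]}{\lambda_i\lambda_k},\qquad|\nabla(y(B))|^2=\sum_{i,j,k}C_{ijk}^2\,y[\lambda_i,\lambda_j]^2.$$
By Cauchy--Schwarz, $y[s,t]^2\leq F[s,t]/(st)$. Symmetrizing in $j$ and $k$, we obtain
\begin{align}
\mathcal E-|\nabla(y(B))|^2&\geq\sum_{i,j,k}\frac{C_{ijk}^2}{\lambda_i\lambda_j\lambda_k}\,F[\lambda_i,\lambda_j]\,(\lambda_j-\lambda_k)\nonumber\\
&=\frac12\sum_{i,j,k}\frac{C_{ijk}^2}{\lambda_i\lambda_j\lambda_k}\big(F[\lambda_i,\lambda_j]-F[\lambda_i,\lambda_k]\big)(\lambda_j-\lambda_k)\ \geq\ 0,\label{eq:pointwise}
\end{align}
because $F$ is convex.

Next we differentiate property (ii), writing $\tilde V=V\circ A$:
$$U_{ij}+\sum_k(z_k-\partial_k)\,\partial_jU_{ik}=\big(\nabla^2\tilde V(T)\,B\big)_{ij}.$$
We multiply by $\eta^2F(B)_{ij}$, where $0\leq\eta\leq1$ is smooth with compact support, sum over $i,j$ and integrate against $\gamma$. The right-hand side is then nonnegative, since $\nabla^2\tilde V$ and $BF(B)$ are positive semidefinite. As $UF(B)=w(B)\geq0$, an integration by parts yields
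$$\EE[\eta^2\mathcal E]\leq\EE\,\Tr\,w(B)+C'\,\EE\big[\eta\,|\nabla\eta|\,|\nabla B|\big],$$
where $C'$ does not depend on $\eta$, by (i). Also $\mathcal E\geq\ell(\eps)^2|\nabla B|^2$. Hence for each $\kappa\in(0,1)$ there is a constant $C_\kappa$, independent of $\eta$, with
$$(1-\kappa)\,\EE[\eta^2\mathcal E]\leq\EE\,\Tr\,w(B)+C_\kappa\,\EE|\nabla\eta|^2.$$
Let $\eta\to1$ with $\sup|\nabla\eta|\to0$, and then let $\kappa\to0$. By Fatou's lemma $\EE\mathcal E\leq\EE\,\Tr\,w(B)$. Together with \eqref{eq:pointwise}, this proves \eqref{eq:energy}.
\end{proof}

\subsection{An inequality in one variable}\label{sec:scalar}

In Section \ref{sec:proofmain} we bound $-\log\rho(f)$ by $\EE\,\Tr\,\psi(B)$, where
\begin{equation}\label{eq:psi}
\psi(t)=-\log\big(t(1-t)\big)+\frac{52}{25}t^2-\frac{337}{75}t+c_0,\qquad c_0=\frac{899}{450}-\frac12\log\frac{72}5=0.66416\ldots
\end{equation}
We now choose the data in \eqref{eq:yw} so that Lemma \ref{lem:energy} controls this quantity. Write $q=1-t$ and $j=t/q$, and take
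\begin{equation}\label{eq:ell}
y_0=-0.586,\qquad
\ell(t)=\begin{cases}\dfrac15+\dfrac53\,t&\text{if }t\leq1/2,\\[3mm]
\dfrac1q\Big(\dfrac12+\dfrac{\min(j,7.5)}{20}\Big)&\text{if }t>1/2.\end{cases}
\end{equation}
This function $\ell$ is nondecreasing. For $t\leq1/2$ we have
$$y=-0.586+\frac15\log(2t)+\frac53\Big(t-\frac12\Big),\qquad w=(1-t)\Big(\frac1{25}+\frac t3+\frac{25}{27}t^2\Big).$$
Since $dj=dt/q^2$, for $1\leq j\leq7.5$ we have
$$y=-0.636+\frac12\log j+\frac j{20},\qquad w=\frac14+\frac j{40}+\frac{j^2}{1200}-\frac{613}{10800\,j}.$$
For $j\geq7.5$, denoting by a dot the derivative in $\log j$, we have $\dot y=7/8$ and $\dot w=49/64-w$. Finally, put
$$\Phi(y)=\frac54\,y_-^2+\frac12\,y_+^2+\frac y2+\frac1{32}.$$

\begin{lemma}\label{lem:scalar}
The function $\Delta=\psi+w-\Phi(y)$ is at most $2/5$ on $(0,1)$.
\end{lemma}

\begin{proof}
The formulas above give the following values, rounded upwards.
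$$\begin{array}{c|cccccccc}
t&0.015&0.025&0.04&0.1&0.2&0.3&0.4&0.5\\\hline
\Delta&.384&.388&.384&.375&.386&.396&.393&.376
\end{array}$$
$$\begin{array}{c|ccccccccccc}
j&1&1.25&1.5&1.8&2.2&2.7&3.3&4&5&6&7.5\\\hline
\Delta&.376&.379&.384&.389&.393&.390&.387&.390&.395&.394&.378
\end{array}$$
Between these points we use an elementary fact. If a $C^1$, piecewise $C^2$ function has second derivative at least $-m$ on an interval of length $d$, then it exceeds the larger of its two endpoint values by at most $md^2/8$.

For $t\leq1/2$ we have $y<0$, so that
$$\Phi(y)=\frac54\,\zeta^2-\frac3{160},\qquad\zeta:=y+\frac15=-1.08070\ldots+\frac15\log t+\frac53\,t.$$

\emph{The range $t\leq0.015$.} We use $\frac54\zeta^2\geq-5\zeta-5$. The terms in $\log t$ cancel, and
\begin{align*}
\Delta&\leq0.2794-\log(1-t)+3.84\,t+2.08\,t^2+w\\
&\leq0.2794+0.0152+0.0576+0.0005+0.0453<0.4.
\end{align*}

\emph{The range $0.015\leq t\leq0.5$.} Differentiating twice in $t$,
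$$\Delta''=\frac1{t^2}\Big(\frac9{10}+\frac\zeta2-\frac53\,t\Big)+\Big(\frac1{q^2}-\frac{50}9\,t\Big)+\Big(\frac{104}{25}+\frac{32}{27}-\frac{125}{18}\Big).$$
The second bracket is positive because $tq^2\leq4/27$. Thus
$$\Delta''\geq\frac{N(t)}{t^2}-1.6,\qquad N(t)=0.359+\frac1{10}\log t-\frac56\,t.$$
The function $N$ is concave, with $N(0.015)>-0.0735$, $N(0.04)>0$, $N(0.25)>0$ and $N(0.5)>-0.15$. On $[0.015,0.04]$ we deduce that $\Delta''\geq-330$, and the first table gives
$$\Delta\leq0.388+330\,(0.015)^2/8<0.4.$$
On $[0.04,0.5]$ we have $N(t)\geq-0.6\,(t-1/4)_+\geq-0.6\,t^2$. So $\Delta''\geq-2.2$ there, and
$$\Delta\leq0.396+2.2\,(0.1)^2/8<0.4.$$

\emph{The range $1\leq j\leq7.5$.} Up to a constant, $\psi=-\log(tq)+q/3+52q^2/25$. For $j\geq1$, both $q$ and $q^2$ are decreasing convex functions of $\log j$. Hence
\begin{equation}\label{eq:psidot}
\dot\psi\leq1-2q,\qquad\ddot\psi\geq2tq\qquad(j\geq1).
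\end{equation}
Since $\Phi'(y)\leq\frac12+y_+$, it follows that
$$\ddot\Delta\geq2tq+\frac{j^2}{300}-\frac{0.06}j-\Phi''(y)\Big(\frac12+\frac j{20}\Big)^2-\frac j{20}\,y_+.$$
The increasing function $y$ vanishes between $j=2.7$ and $j=2.75$, and it equals $0.746\ldots$ at $j=7.5$. Where $y<0$ we have $\Phi''=5/2$, and $\ddot\Delta\geq0.39-0.06-1.02>-0.7$. Where $y>0$ we have $\Phi''=1$ and $y\leq3/4$, so
$$\ddot\Delta\geq0.2-0.03-\frac14-\Big(\frac{7j}{80}-\frac{j^2}{1200}\Big)\geq-0.08-0.61>-0.7.$$
Consecutive points of the second table have ratio at most $1.25$. Therefore
$$\Delta\leq0.395+0.7\,(\log1.25)^2/8<0.4.$$

\emph{The range $j\geq7.5$.} Here $w$ increases from $0.476\ldots$ to $49/64$, and $y>0$. By \eqref{eq:psidot},
$$\dot\Delta\leq1-2q+\frac{49}{64}-0.47-\frac78\Big(y+\frac12\Big)\leq0.86-\Big(2q+\frac78\,y\Big).$$
The last bracket exceeds $0.88$ at $j=7.5$, and its derivative $49/64-2tq$ is positive. So $\Delta$ decreases on this range, and $\Delta\leq0.378$.
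\end{proof}

\section{Proof of the main results}

\subsection{Proof of Theorem \ref{thm:main}}\label{sec:proofmain}

By Section \ref{sec:reduction} we may assume that $f=e^{-W}$ with $W$ regular. Let $y$ and $w$ be given by \eqref{eq:yw} and \eqref{eq:ell}. The function $g=y+1/8$ satisfies the assumptions of Proposition \ref{prop:map}, which we apply with $V=W/3$. Replacing $f$ by $|\det A|\,f\circ A$, we may assume that $A=I$. We then have
\begin{equation}\label{eq:setting}
U>0,\qquad3\,\delta U=\nabla W(T)+3\theta,\qquad\EE T=0,\qquad\EE y(B)=-\frac18I.
\end{equation}
The first lemma bounds the cost of working with the law of $T(\xi)$ in place of $f$.

\begin{lemma}\label{lem:cost}
$\EE W(T)\leq h(\gamma)-\EE\log\det(3U)+\EE\,\Tr(2I-3B)$.
\end{lemma}

\begin{proof}
Let $S$ be the Brenier map from $\gamma$ to $f$. By Theorem \ref{thm:caf} it is smooth and Lipschitz, and $DS$ is positive definite. Since $f$ is centered, $\EE S=\EE T=0$. The convexity of $W$, \eqref{eq:setting} and \eqref{eq:ibp} give
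\begin{align*}
\EE W(S)-\EE W(T)&\geq\EE[\nabla W(T)\cdot(S-T)]=3\,\EE[\delta U\cdot(S-T)]\\
&=\EE\,\Tr(3U\,DS)-3\,\EE\,\Tr(I-B).
\end{align*}
As $U$ and $DS$ are positive definite, the eigenvalues of $3U\,DS$ are positive. Therefore
$$\Tr(3U\,DS)\geq n+\log\det(3U)+\log\det DS.$$
Finally $\EE W(S)=h(f)=h(\gamma)+\EE\log\det DS$ by \eqref{eq:change}. The terms in $\log\det DS$ cancel, and we obtain the claim.
\end{proof}

The second lemma is where the negative correlation is used.

\begin{lemma}\label{lem:coupling}
We have
$$\log\rho(f)\geq h(\gamma)+2\,\EE\log\det B-\frac n2\log Q-\EE W(T),$$
where
$$Q=\frac1n\,\EE\,\Tr\Big(\frac{13}5B^2-\frac{28}{15}B+\frac{28}{45}I\Big).$$
\end{lemma}

\begin{proof}
Let $\xi'$ be as in \eqref{eq:hermite} with $r=-2/3$. Set $X=T(\xi)$, $X'=T(\xi')$ and $Z=X+X'$. The vectors $(X,X')$ and $Z$ have bounded densities and finite second moments, so their entropies are finite. By Pr\'ekopa's theorem, the function
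$$\Lambda(z)=\log\int e^{-W(x)/2-W(z-x)/2}\,dx$$
is concave, and $\Lambda(0)=\log\rho(f)$. The Gibbs variational principle, applied to the law of $X$ given $Z=z$, yields
$$\Lambda(z)\geq h(X\mid Z=z)-\frac12\,\EE\big[W(X)+W(X')\mid Z=z\big].$$
Since $\EE Z=0$ and the map $(x,x')\mapsto(x,x+x')$ preserves volume, Jensen's inequality gives
\begin{equation}\label{eq:jensen}
\log\rho(f)\geq\EE\Lambda(Z)\geq h(X,X')-h(Z)-\EE W(T).
\end{equation}
The map $T$ is a diffeomorphism and $1-r^2=5/9$, so
\begin{equation}\label{eq:joint}
h(X,X')=2h(\gamma)+\frac n2\log\frac59+2\,\EE\log\det B.
\end{equation}
To estimate $h(Z)$ we use \eqref{eq:hermite}. The Hermite components of $T$ satisfy $T_0=0$, $\EE|T_1|^2=|\EE B|^2$ and $\sum_kk\,\EE|T_k|^2=\EE|B|^2$. For $k\geq2$ we have $2(1+r^k)\leq13k/9$. Hence
$$\EE|Z|^2=2\sum_{k\geq1}(1+r^k)\,\EE|T_k|^2\leq\frac23|\EE B|^2+\frac{13}9\big(\EE|B|^2-|\EE B|^2\big).$$
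Using $|\EE B|^2\geq\frac43\EE\,\Tr B-\frac49n$, we get
$$\frac95\,\EE|Z|^2\leq\frac{13}5\,\EE|B|^2-\frac75\,|\EE B|^2\leq nQ.$$
Gaussian vectors maximize entropy under a second moment constraint, so
$$h(Z)\leq h(\gamma)+\frac n2\log\frac{5Q}9.$$
We conclude by inserting this bound and \eqref{eq:joint} into \eqref{eq:jensen}.
\end{proof}

We can now finish the proof. Since $\det U=\det(I-B)/\det B$, Lemmas \ref{lem:cost} and \ref{lem:coupling} give
$$-\log\rho(f)\leq-\EE\log\det\big(B(I-B)\big)+\EE\,\Tr(2I-3B)-n\log3+\frac n2\log Q.$$
By concavity, $\frac12\log Q\leq\frac45Q-\frac12+\frac12\log\frac58$. Collecting terms, we recognize the function $\psi$ of \eqref{eq:psi}:
$$-\log\rho(f)\leq\EE\,\Tr\,\psi(B).$$
On the other hand, $\EE y(B)=-I/8$, so Lemma \ref{lem:energy} gives
$$\EE\,\Tr\,\Phi(y(B))\leq\EE\,\Tr\,w(B)+\frac n{32}-\frac n{16}+\frac n{32}=\EE\,\Tr\,w(B).$$
By Lemma \ref{lem:scalar},
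$$-\log\rho(f)\leq\EE\,\Tr\,\psi(B)\leq\EE\,\Tr\,\Delta(B)\leq\frac{2n}5.$$
The statement about convex bodies is the case $f=\mathbf 1_K/\Vol(K)$, and $e^{-2/5}=0.6703\ldots>2/3$. \qed

\subsection{Proof of Theorem \ref{thm:cover}}

We argue as in \cite{hstv}. We may assume that $K$ is centered. Let $L=\lambda(K\cap-K)$. Then $L=-L\subset\lambda K$, so $K-L\subset(1+\lambda)K$. By Theorems \ref{thm:rogers} and \ref{thm:main}, the number of translates of $L$ needed to cover $K$ is at most
$$\vartheta_n\,\frac{\Vol(K-L)}{\Vol(L)}\leq\vartheta_n\,\frac{(1+\lambda)^n}{\lambda^n\rho(K)}\leq\vartheta_n\,e^{2n/5}\Big(1+\frac1\lambda\Big)^n.$$
The same translates of $\lambda K$ also cover $K$. Letting $\lambda\to1$, we obtain
$$N_n\leq\vartheta_n\,(2e^{2/5})^n\leq\vartheta_n\,(2.984)^n.$$
Finally, $\log(3/2.984)>0.0053$, while $n^{-1}\log\vartheta_n$ is decreasing and is smaller than $0.0052$ at $n=2000$. Hence $N_n\leq3^n$ for all $n\geq2000$. \qed

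\end{document}
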